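\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Cord}{\mathrm{Cord}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bt}{\mathbf{t}}

\title{The full augmentation--sheaf correspondence for links}
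\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every link in $\bbR^3$ or $S^3$, we show that augmentations of the framed cord algebra, up to dilation, are in bijection with all simple sheaves along the conormal bundle, up to local systems. This includes the sheaves previously thought to be sporadic. The bijection comes from an equivalence between the entire dg category of sheaves modulo local systems and the derived category of an explicit dg algebra. That algebra is the cord algebra for non-split links in $S^3$, and is quasi-isomorphic to the Legendrian dga for links in $\bbR^3$. As applications, we compute fully noncommutative knot contact homology in every degree and prove that it is a complete knot invariant.
\end{abstract}

\maketitle

\section{Introduction}

Holomorphic curves and microlocal sheaves each attach an invariant to a Legendrian submanifold. The first is a differential graded algebra (dga) with its augmentations, and the second is a category of sheaves with prescribed micro-support. For Legendrian links in the standard contact $\bbR^3$, augmentations and simple sheaves form equivalent categories \cite{NRSSZ}. We compare the two theories for the conormal tori $\Lambda_L$ of a smooth link $L$. The dga is then that of knot contact homology \cite{EENS}, and its degree zero homology is the framed cord algebra \cite{Ng1,CELN}.

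Let $L$ be a framed oriented link with $r$ components in $X=\bbR^3$ or $S^3$, and let $k$ be a field. Let $\cA ug$ be the set of augmentations of the framed cord algebra modulo dilations. Let $\widetilde\cM$ be the set of simple sheaves along $\Lambda_L$, with Maslov potential zero, up to isomorphism modulo local systems. Gao identified these sets for knots \cite{Gao1}. For links, he singled out a subset $\cM\subset\widetilde\cM$, which is often proper, and stated a bijection $\cA ug\cong\cM$ \cite[Theorem 1.1]{Gao2}. The remaining sheaves were called sporadic. We show that no sheaf has to be removed.

\begin{thm}\label{main}
The action of cords on microstalks gives a bijection
$$\widetilde\cM\cong\cA ug.$$
More generally, for every $\mathbf d\in\bbZ_{\ge0}^r$, it gives a bijection between isomorphism classes of pure sheaves of microlocal rank $\mathbf d$ modulo local systems and isomorphism classes of representations of the cord algebra with dimension vector $\mathbf d$.
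\end{thm}

\begin{rmk}
Theorem \ref{main} corrects \cite{Gao2} as well as extending it. Our bijection restricts on $\cM$ to the map defined there. That map is therefore injective, but it is onto only when $\cM=\widetilde\cM$. In Section \ref{example} we find the augmentation of the sporadic sheaf of the Hopf link, and locate the step of \cite{Gao2} that fails for it.

The comparison in \cite{Gao2} was used to conclude that there can be more simple sheaves than objects of the positive augmentation category \cite[Corollary 1.8]{GL}, and hence that the correspondence fails in $J^1S^2$ \cite[Introduction]{Liu}. This excess does not occur. The main theorem of \cite{GL} is unaffected. Together with Theorem \ref{main}, it shows that in characteristic two both categories have the same isomorphism classes.
\end{rmk}

Theorem \ref{main} follows from an equivalence of categories with no restriction on ranks, degrees or morphisms. In Section \ref{dgcord} we build a \emph{dg cord algebra} $\cC$ from chains of paths in $X\setminus L$. In the next three theorems $k$ may be a field or $\bbZ$.

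\begin{thm}\label{derived}
For a framed oriented link $L$ in any connected oriented $3$-manifold $X$, the microstalk functor is an equivalence of dg categories
$$Sh_{\Lambda_L}(X)/Loc(X)\simeq\D(\cC).$$
The algebra $H_0(\cC)$ is the cord algebra $\Cord$. For $n\geq1$, $H_n(\cC)$ is the $n$-th homology of the space of paths in $X\setminus L$ with endpoints among $r$ base points, one near each component. In particular, for every non-split link in $S^3$,
$$Sh_{\Lambda_L}(S^3)/Loc(S^3)\simeq\D(\Cord).$$
\end{thm}

Let $\cA_L$ be the fully noncommutative Legendrian dga of $\Lambda_L$ from \cite{EENS}, with one idempotent for each component. For a knot $K$, its homology is the knot contact homology $HC_*(K)$.

\begin{thm}\label{dga}
For every link in $\bbR^3$, the dga $\cA_L$ is quasi-isomorphic to $\cC$. Hence $Sh_{\Lambda_L}(\bbR^3)/Loc(\bbR^3)\simeq\D(\cA_L)$. For a knot $K$ with group $G$,
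$$HC_n(K)\cong(kG)^{\otimes(n+1)}\qquad(n\ge1),$$
and the ring structure is given by \eqref{HC}.
\end{thm}

\begin{thm}\label{complete}
Let $K,K'\subset\bbR^3$ be oriented knots. If $HC_*(K)\cong HC_*(K')$ as graded $k$-algebras, then $K$ and $K'$ are isotopic up to mirroring and orientation reversal. If the isomorphism preserves the classes of the meridian and the Seifert longitude, they are isotopic as oriented knots. Only degrees $0$ and $1$ are needed.
\end{thm}

A topological description of knot contact homology beyond degree zero was asked for in \cite{Ng1,Ng2}. The conormal torus is a complete invariant \cite{She}. So is an enhanced contact homology, which uses an extra cotangent fiber and a product counting disks with two positive punctures \cite{ENS}. Theorem \ref{complete} answers the question, left open in \cite{ENS}, of whether the enhancement can be dropped. We do not decide whether $HC_0$ alone suffices. We also do not treat the deformation by the variable $U$, or compare $\D(\cA_L)$ with the $A_\infty$-structure of the positive augmentation category.

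The proofs rest on three points.
\begin{enumerate}
\item Cords act on the microstalk of any complex of sheaves, so there is no need to find a representative in degree zero. The complex attached to an augmentation can have cohomology in both degrees $0$ and $1$.
\item The element $1-\mu$ is not a zero divisor in the group ring of a boundary torus. For this reason a naive chain-level version of the cord relations already has the correct homotopy type.
\item The group $HC_1(K)$ is a free $kG$-module, and Poincar\'e duality shows that its $HC_0(K)$-linear endomorphisms are $kG$-linear. This recovers $kG$.
\end{enumerate}

The closest earlier work is the announcement \cite{BEY} of Berest, Eshmatov and Yeung, which builds on \cite{GMV}. They define a link dg category by closing a braid, and identify perverse sheaves on $\bbR^3$ with modules over its degree zero homology. Theorem \ref{main} for $\bbR^3$ could also be deduced from that statement. The braid presentation in Section \ref{legdga} is a version of theirs. Its comparison with the fully noncommutative dga is stated without proof in \cite{BEY}, so we prove what we need. The first arXiv version of \cite{Yeu} extends their category to other framed submanifolds. The description of $HC_0$ by the group ring is due to \cite{Ng1,CELN}. Chains on the loop space of the complement compute the wrapped Floer cohomology of a fiber \cite{Asp}. An abstract equivalence between sheaves and dga modules is expected from \cite{EL,AE,GPS}, which we do not use. To our knowledge, the explicit equivalence of Theorem \ref{derived}, the computation of the higher homology, and Theorem \ref{complete} are new.

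Section \ref{aug} treats the cord algebra and its dg version, and Section \ref{sh} describes sheaves as modules. Section \ref{corr} proves Theorems \ref{main} and \ref{derived}. Section \ref{kch} proves Theorems \ref{dga} and \ref{complete}.

\begin{notation}\leavevmode
\begin{itemize}
\item $L=K_1\sqcup\dots\sqcup K_r$ and $Y=X\setminus L$. The torus $T_s$ bounds a tubular neighborhood of $K_s$. It carries a meridian $m_s$ and the framing curve $\ell_s$, both based at a point $x_s$. We put $T=\bigsqcup T_s$.
\item $R=\prod_s k[\lambda_s^{\pm1},\mu_s^{\pm1}]$, with idempotents $e_s$. We put $u=\sum_s(e_s-\mu_s)$ and $\bar R=R/uR=\prod_sk[\lambda_s^{\pm1}]$.
\item Algebras are graded homologically and sheaves cohomologically, with $H_n=H^{-n}$. The unbounded dg derived category of left dg modules is $\D(-)$. Limits of dg categories are homotopy limits.
\end{itemize}
\end{notation}

\section{Augmentations}\label{aug}

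\subsection{The framed cord algebra}
Homotopy classes of framed cords are the homotopy classes of paths in $Y$ with endpoints among the $x_s$. They form a groupoid $\Pi$ under concatenation. Let $k\Pi$ be its algebra, in which non-composable paths multiply to zero. There is a homomorphism $R\to k\Pi$ with $\lambda_s\mapsto\ell_s$ and $\mu_s\mapsto m_s$.

The framed cord algebra \cite[Section 2.1]{Gao2} is generated by commuting invertible elements $\lambda_s,\mu_s$ and by symbols $[g]$ for $g\in\Pi$. Its relations are
\begin{equation}\label{rel}
[1_s]=1-\mu_s,\qquad[\gamma g\gamma']=\gamma[g]\gamma',\qquad[g][h]=[gh]-[gm_th].
\end{equation}
Here $\gamma,\gamma'$ are peripheral loops at the ends of $g$, written outside the bracket as monomials in the $\lambda$'s and $\mu$'s. In the last relation, $g$ ends and $h$ starts at $x_t$. These relations make sense for other algebras in place of $k\Pi$.

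\begin{defn}\label{defC}
Let $\iota:R\to\Gamma$ be a homomorphism of dg algebras, and let $[\Gamma]$ be a copy of the complex $\Gamma$. Put
$$\sC(\Gamma)=\big(R\oplus[\Gamma]\big)\big/\{au-[\iota(a)]:a\in R\}.$$
Its product extends that of $R$ by
$$a[g]b=[\iota(a)g\iota(b)],\qquad[g][h]=[g\,\iota(u)\,h].$$
\end{defn}

The relations form an ideal because $u$ is central in $R$. From now on we omit $\iota$.

\begin{lem}\label{ses}
There is an exact sequence of complexes
$$0\to\Gamma\xrightarrow{[\,\cdot\,]}\sC(\Gamma)\to\bar R\to0,$$
and $H_*\sC(\Gamma)\cong\sC(H_*\Gamma)$ as graded algebras.
\end{lem}

\begin{proof}
The complex $\sC(\Gamma)$ is the pushout of $u:R\to R$ along $\iota$, and $u$ is injective with cokernel $\bar R$. This gives the sequence. Elements of $\bar R$ lift to cycles in $R$, so the sequence stays short exact on homology. By the five lemma, the natural algebra map $\sC(H_*\Gamma)\to H_*\sC(\Gamma)$ is bijective.
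\end{proof}

We write $\Cord=\sC(k\Pi)$. This is the framed cord algebra with one idempotent for each component. For a knot it is exactly the algebra presented by \eqref{rel}.

\subsection{Augmentation moduli}
Let $k$ be a field. An \emph{augmentation} $\epsilon$ assigns values in $k$ to the cords and to the $\lambda_s^{\pm1},\mu_s^{\pm1}$, subject to \eqref{rel}. A \emph{dilation} $(\delta_s)\in(k^*)^r$ multiplies the value of each cord from $x_s$ to $x_t$ by $\delta_s/\delta_t$. The set of orbits is $\cA ug$. The \emph{dimension vector} of a $\Cord$-module $Q$ is $(\dim e_sQ)_s$.

\begin{lem}\label{augmod}
$\cA ug$ is the set of isomorphism classes of $\Cord$-modules with dimension vector $(1,\dots,1)$.
\end{lem}

\begin{proof}
Choose a basis vector of each $e_sQ$. Then $\lambda_s$, $\mu_s$ and each cord, as a map $e_tQ\to e_sQ$, act by scalars. These scalars define a module exactly when they satisfy \eqref{rel}. Changing the basis vectors is a dilation.
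\end{proof}

\subsection{The dg cord algebra}\label{dgcord}
Let $\Omega_{st}Y$ be the space of Moore paths from $x_s$ to $x_t$. The dg algebra $\bigoplus_{s,t}C_*(\Omega_{st}Y)$ receives a map from $\bigoplus_sC_*(\Omega T_s)$. The latter maps quasi-isomorphically onto $R$, since tori are aspherical.

We will use a standard fact, left properness. Let $f$ be a quasi-equivalence of non-negatively graded dg categories whose morphism complexes are degreewise free over $k$. Then the pushout of $f$ along a semi-free extension is again a quasi-equivalence. To see this, attach one generator at a time, filter by the number of its occurrences, and apply the K\"unneth formula.

Replace $\bigoplus C_*(\Omega_{st}Y)$ by a quasi-isomorphic semi-free extension of $\bigoplus C_*(\Omega T_s)$, and push out to $R$. This gives a non-negatively graded model $\Gamma_Y$ of $\bigoplus C_*(\Omega_{st}Y)$ with a strict homomorphism $R\to\Gamma_Y$.

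\begin{defn}
The \emph{dg cord algebra} of $L$ is $\cC=\sC(\Gamma_Y)$.
\end{defn}

By Lemma \ref{ses},
\begin{equation}\label{homC}
H_0(\cC)=\Cord,\qquad H_n(\cC)=\bigoplus_{s,t}H_n(\Omega_{st}Y;k)\quad(n\ge1).
\end{equation}

\section{Sheaves}\label{sh}

\subsection{Invariants}
Let $Sh_{\Lambda_L}(X)$ be the dg derived category of sheaves of $k$-modules whose micro-support at infinity lies in $\Lambda_L$. Equivalently, the restrictions to $L$ and to $Y$ are locally constant; see \cite[Proposition 8.4.1]{KS} and \cite[Section 3.1]{Gao2}. The locally constant objects form the subcategory $Loc(X)$.

Monodromy gives equivalences
$$Loc(Y)\simeq\D(\Gamma_Y),\qquad Loc(T)\simeq\D(R),\qquad Loc(L)\simeq\D(\bar R).$$
A path acts from the stalk at its end to the stalk at its start. Pullback along $T\to Y$ and along the projection $\varpi:T\to L$ is restriction of scalars.

\begin{lem}\label{triples}
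$Sh_{\Lambda_L}(X)$ is equivalent to the dg category $\cT$ of triples $(V,W,\tau)$, where $V\in\D(\Gamma_Y)$, $W\in\D(\bar R)$, and $\tau:W\to V$ is a morphism in $\D(R)$.
\end{lem}

\begin{proof}
Let $i$ and $j$ be the inclusions of $L$ and $Y$. By open--closed gluing, a sheaf is a triple consisting of $V$ on $Y$, $W$ on $L$, and a map $W\to i^{-1}Rj_*V$. For locally constant $V$, we have $i^{-1}Rj_*V=R\varpi_*(V|_T)$. By adjunction the map is a morphism $\varpi^{-1}W\to V|_T$.
\end{proof}

The \emph{microstalk} of $\cF=(V,W,\tau)$ is $Q(\cF)=\mathrm{cone}(\tau)\in\D(R)$. It vanishes exactly when $\cF\in Loc(X)$.

\subsection{Sheaf moduli}\label{moduli}
Let $k$ be a field. We call $\cF$ \emph{pure of microlocal rank} $\mathbf d=(d_s)$ if each $e_sQ(\cF)$ is quasi-isomorphic to $k^{d_s}$ in degree zero. For $\mathbf d=(1,\dots,1)$ these are the simple sheaves with Maslov potential zero of \cite{Gao2}. Their isomorphism classes in $Sh_{\Lambda_L}(X)/Loc(X)$ form $\widetilde\cM$.

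One could allow only bounded complexes, or only those with finite-dimensional stalks, both among sheaves and among local systems. We will see that for $X=\bbR^3$ or $S^3$ this does not change the sets of isomorphism classes.

The subset $\cM$ of \cite[Section 3.4]{Gao2} consists of classes of certain direct sums $\cF_{red}\oplus\cF_{deg}[-1]$. Here $L=L_{red}\sqcup L_{deg}$, the sheaf $\cF_{red}$ lies in degree zero and is simple along $\Lambda_{L_{red}}$, and $\cF_{deg}$ is a rank one local system on $L_{deg}$.

\subsection{Sheaves as modules}\label{modules}
Write $\Gamma=\Gamma_Y$. Define a dg algebra
$$\cB=\begin{pmatrix}\Gamma&\Gamma v\\ c\,\Gamma&\sC(\Gamma)\end{pmatrix},$$
whose off-diagonal entries are copies of $\Gamma$. The symbols $c$ and $v$ are cycles of degree zero that commute with $R$, and they satisfy $vc=u$ and $cgv=[g]$. Equivalently, $\cB$ is the result of Definition \ref{defC} for $R\times R\to M_2(\Gamma)$, with $(1,u)$ in place of $u$. Let $p$ and $q$ be the two diagonal idempotents, so that $q\cB q=\cC$.

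A dg $\cB$-module $N$ is the same as a quadruple $(V,Q,c,v)$. Here $V=pN$ is a dg $\Gamma$-module, $Q=qN$ is a dg $R$-module, and $c:V\to Q$ and $v:Q\to V$ are $R$-linear chain maps with
\begin{equation}\label{canvar}
vc=u,\qquad cv=u.
\end{equation}
These are the canonical and variation maps familiar from perverse sheaves on a disk \cite{GMV}. The next proposition says that requiring \eqref{canvar} strictly loses no homotopical information.

\begin{prop}\label{key}
There is an equivalence $\Theta:\D(\cB)\to Sh_{\Lambda_L}(X)$ such that $\Theta N$ restricts to $pN$ on $Y$ and has microstalk $qN$.
\end{prop}

\begin{proof}
Let $\bar R'=R\oplus R\theta$, with $|\theta|=1$, $\theta^2=0$ and $d\theta=u$. The map $\bar R'\to\bar R$ is a quasi-isomorphism of $R$-algebras, so we may use $\bar R'$ to define $\cT$. Given $N=(V,Q,c,v)$, let $W=V\oplus Q[-1]$ be the fiber of $c$, with
$$d(x,y)=(dx,cx-dy),\qquad\theta(x,y)=(vy,0),\qquad\tau(x,y)=x.$$
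By \eqref{canvar}, the operator $d\theta+\theta d$ on $W$ is multiplication by $u$. So $W$ is a dg $\bar R'$-module. Also $\mathrm{cone}(\tau)\simeq Q$.

This construction preserves quasi-isomorphisms and cones. It therefore defines an exact functor $\Theta:\D(\cB)\to\cT$ that commutes with the projections of both categories to $\D(\Gamma)$. We compare the adjoints and the kernels of these projections.

\emph{Adjoints.} For a dg $\Gamma$-module $V$, put $V_!=(V,V,1,u)$ and $V_*=(V,V,u,1)$. Every $\Gamma$-linear map $V\to pN$ extends uniquely to a map $V_!\to N$. Every $\Gamma$-linear map $pN\to V$ extends uniquely to a map $N\to V_*$. All the functors involved preserve quasi-isomorphisms. Hence $V\mapsto V_!$ and $V\mapsto V_*$ are left and right adjoint to $\D(\cB)\to\D(\Gamma)$.

The left and right adjoints of $\cT\to\D(\Gamma)$ send $V$ to
$$(V,0,0)\quad\text{and}\quad(V,\Hom_R(\bar R',V),\mathrm{ev}_1).$$
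The first is $\Theta V_!$, because the fiber of the identity is acyclic. The second is $\Theta V_*$. Indeed, an $R$-linear map $f:W'\to V$ from a dg $\bar R'$-module lifts uniquely to an $\bar R'$-linear map into the fiber of $u$, namely $w\mapsto(fw,f\theta w)$. Thus $\Theta$ induces quasi-isomorphisms on $\mathrm{RHom}(V_!,N)$ and on $\mathrm{RHom}(N,V_*)$ for all $N$.

\emph{Kernels.} By Lemma \ref{ses}, we have $\cB/\cB p\cB=\bar R$, and left multiplication by $c$ is injective on $p\cB$. So as a right module,
$$\cB p\cB=p\cB\oplus c\,p\cB\cong(p\cB)^{\oplus2}.$$
It follows that $N\to\bar R\otimes^{\mathbb L}_{\cB}N$ is an isomorphism whenever $pN$ is acyclic. Therefore restriction $\D(\bar R)\to\D(\cB)$ is fully faithful, and its image is the kernel of the projection. The kernel in $\cT$ consists of the triples $(0,W,0)$, and is also $\D(\bar R)$. On these kernels $\Theta$ is the shift $Q\mapsto Q[-1]$, which is an equivalence.

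\emph{Conclusion.} For any $N$ and $N'$, the cones of $(pN)_!\to N$ and $N'\to(pN')_*$ lie in the kernel. So $\mathrm{RHom}(N,N')$ is built by exact triangles from the three cases just treated, and $\Theta$ is fully faithful. Every triple $(V,W,\tau)$ is an extension of $(0,W,0)$ by $(V,0,0)$. Hence $\Theta$ is essentially surjective.
\end{proof}

\section{Correspondence}\label{corr}

\subsection{From sheaves to augmentations}

\begin{proof}[Proof of Theorem \ref{derived}]
The functor $\D(\cB)\to\D(\cC)$, $N\mapsto qN$, has the left adjoint $\cB q\otimes^{\mathbb L}_{\cC}(-)$. The unit of this adjunction is an isomorphism, since $q\cB q=\cC$. Hence $\D(\cC)$ is the quotient of $\D(\cB)$ by the kernel of the functor. By Proposition \ref{key}, this kernel is $Loc(X)$.

The homology of $\cC$ is given by \eqref{homC}. The complement of a non-split link in $S^3$ is aspherical by the sphere theorem. In that case $\cC\to\Cord$ is a quasi-isomorphism.
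\end{proof}

For the rest of this section, $k$ is a field and $X=\bbR^3$ or $S^3$. For any $\cF$, the space $H_0Q(\cF)$ is a $\Cord$-module. If $\cF$ is simple, Lemma \ref{augmod} turns this module into a class $\epsilon_\cF\in\cA ug$.

Suppose that $\cF$ is simple and lies in degree zero. Then the component of $c$ at $K_s$ is the quotient map $f_s:e_sV\to e_sV/e_sW\cong k$. By \eqref{canvar}, the component of $v$ is $(1-m_s)f_s^{-1}$, for any right inverse $f_s^{-1}$. So a cord $g$ from $x_s$ to $x_t$ has value
$$\epsilon_\cF(g)=f_s\,g\,(1-m_t)f_t^{-1},$$
while $\lambda_s$ and $\mu_s$ act by the induced maps on the quotient. These are the formulas of \cite[Section 4.1]{Gao2}. A summand of $\cF_{deg}[-1]$ on $K_s$ with monodromy $\alpha$ gives $\mu_s=1$ and $\lambda_s=\alpha$, and all cords meeting $K_s$ have value zero. Thus on $\cM$ we recover Gao's map.

\subsection{From augmentations to sheaves}
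For a $\Cord$-module $Q$, define
$$N_Q=H_0(\cB)q\otimes_{\Cord}Q,\qquad\cF_Q=\Theta N_Q.$$
We regard $N_Q$ as a dg module through $\cB\to H_0(\cB)$. Then $qN_Q=Q$. The stalk of $\cF_Q$ on $K_s$ is the fiber of $c:e_spN_Q\to e_sQ$, so it lies in degrees $0$ and $1$.

\begin{lem}\label{finite}
If $Q$ is finite-dimensional, so are the stalks of $\cF_Q$.
\end{lem}

\begin{proof}
Choose finitely many $g_i\in\Pi$ from $x_1$ to $x_{s_i}$, with every component occurring, such that the meridians $h_i=g_im_{s_i}g_i^{-1}$ generate $\pi_1(Y,x_1)$. Put $V=pN_Q$ and $V'=\sum_ig_ivQ\subset e_1V$. The space $V'$ is finite-dimensional.

The operator $1-h_i=g_ivcg_i^{-1}$ maps $e_1V$ into $V'$. So each $h_i$ preserves $V'$, and therefore $\pi_1(Y,x_1)$ does. Hence $V'$ contains $gvQ$ for every $g\in\Pi$ starting at $x_1$. These subspaces span $e_1V$, because $Q$ generates $N_Q$. Thus $e_1V=V'$.
\end{proof}

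\subsection{Proof of the correspondence}

\begin{proof}[Proof of Theorem \ref{main}]
The functor $H_0Q(-)$ inverts every morphism whose cone is a local system. It therefore descends to isomorphism classes in the quotient. It sends $\cF_Q$ to $Q$, so it reaches every module.

Now let $\cF=\Theta N$ be pure, and put $Q=H_0(qN)$. Since $\cB$ is non-negatively graded, the truncations of $N$ are dg modules. We obtain morphisms
$$N\longleftarrow N_{\ge0}\longrightarrow H_0(N)\longleftarrow N_Q.$$
Here $N_{\geq0}$ is the truncation that keeps $H_n$ for $n\ge0$, and the last arrow is the action map. The complex $qN$ has homology only in degree zero. So each arrow is a quasi-isomorphism on microstalks, and its cone is a local system. Hence $\cF\cong\cF_Q$ in the quotient, and the class of $\cF$ is determined by $Q$.

If $\cF$ is bounded, or has finite-dimensional stalks, then the same holds for all four terms and all three cones, by Lemma \ref{finite}. So the proof applies to each convention of Section \ref{moduli}. For $\mathbf d=(1,\dots,1)$, apply Lemma \ref{augmod}.
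\end{proof}

\subsection{An example}\label{example}
Let $L$ be the positive Hopf link. Its group is free abelian on $m_1,m_2$, with $\ell_1=m_2$ and $\ell_2=m_1$. Fix a path between $x_1$ and $x_2$, and use it to identify the two stalks of any local system on $Y$.

Let $\alpha\in k\setminus\{0,1\}$. Take the rank one local system on which $m_1=1$ and $m_2=\alpha$. Let $e_1Q=e_2Q=k$, with $(\lambda_1,\mu_1)=(\alpha,1)$ and $(\lambda_2,\mu_2)=(1,\alpha)$. Define the components of $c$ and $v$ by
$$c_1=0,\quad v_1=1,\qquad c_2=1,\quad v_2=1-\alpha.$$
These data satisfy \eqref{canvar}, so they define a simple sheaf $\cF$.

Omitting $e_1Q$ gives a submodule. It corresponds to the extension by zero of a rank one local system on $X\setminus K_2$. The quotient corresponds to a rank one local system on $K_1$, with monodromy $\alpha$, placed in degree $1$. The extension is non-split because $v_1\ne0$. For $X=S^3$, this is the sporadic sheaf of \cite[Section 3.4]{Gao2}. Its augmentation $\epsilon$ has $\epsilon(\lambda_1)=\alpha$, and its values on the basic cords are
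$$(\epsilon_{st})=(c_sv_t)=\begin{pmatrix}0&0\\1&1-\alpha\end{pmatrix}.$$

No element of $\cM$ has this augmentation. If $K_1\subset L_{deg}$, then $\epsilon_{21}$ would vanish. If $K_1\subset L_{red}$, then $c_1$ would be surjective. All cords starting on $K_1$ have value zero, so $c_1$ would kill the image of $1-m$ for every meridian $m$. It would then factor through the coinvariants of the link group, forcing $\epsilon(\lambda_1)=1$. In particular, over a finite field with more than two elements, $\cM$ has fewer elements than $\cA ug$.

The construction of \cite[Section 4.2.3]{Gao2} fails at this augmentation. It prescribes a vector space with basis $R_0,R_1$, on which
$$m_1R_0=R_0+R_1,\quad m_1R_1=R_1,\qquad m_2R_0=R_0,\quad m_2R_1=\alpha R_1.$$
These two operators do not commute, so they do not define a representation of the link group.

\section{Knot contact homology}\label{kch}

\subsection{The Legendrian dga}\label{legdga}
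Let $L\subset\bbR^3$ be the closure of an $n$-strand braid $\beta$, with the blackboard framing. Let strand $i$ lie on $K_{\{i\}}$. Changing the framing only multiplies each $\lambda_s$ by a power of $\mu_s$.

Consider the path algebra with vertices $p,q_1,\dots,q_n$ and arrows $c_i=q_ic_ip$ and $v_i=pv_iq_i$. Let $\cB_n$ be obtained from it by inverting each $\mu_i=q_i-c_iv_i$ at the vertex $q_i$. Then $m_i=p-v_ic_i$ has inverse $p+v_i\mu_i^{-1}c_i$. Following \cite{GMV,BEY}, the braid generator $\sigma_j$ acts on $\cB_n$ by exchanging $q_j$ and $q_{j+1}$ and by
\begin{equation}\label{gmv}
v_j\mapsto m_jv_{j+1},\quad c_j\mapsto c_{j+1}m_j^{-1},\quad v_{j+1}\mapsto v_j,\quad c_{j+1}\mapsto c_j.
\end{equation}
It fixes the other generators. Write $\beta(q_i)=q_{\pi(i)}$ and $q=\sum q_i$. Let $\mathbf c$ be the column of the $c_i$, let $\mathbf v$ be the row of the $v_i$, and put $\bA=\mathbf c\mathbf v$. Define invertible matrices over $q\cB_nq$ by
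$$\beta(\mathbf c)=\Phi^L\mathbf c,\qquad\beta(\mathbf v)=\mathbf v\Phi^R.$$

In this notation, \cite[Theorem 1.1]{EENS} reads as follows. The dga $\cA_L$ is freely generated over $R$ by the entries of $n\times n$ matrices $\bA,\bB,\bC,\bE$ of degrees $0,1,1,2$, except that $\bA_{ii}=1-\mu_{\{i\}}$ and $\bB_{ii}=0$. The differential is given by $\partial\bA=0$ and
\begin{equation}\label{eens}
\begin{aligned}
\partial\bB&=\Phi^L\bA\Phi^R-\bt^{-1}\bA\bt,\\
\partial\bC&=\bA\Phi^R-\bA\bt,\\
\partial\bE&=\bB(\Phi^R)^{-1}-\bB\bt^{-1}+\Phi^L\bC\bt^{-1}-\bt^{-1}\bC(\Phi^R)^{-1}.
\end{aligned}
\end{equation}
In $\Phi^L$ and $\Phi^R$, the strand variable $\mu_i$ is specialized to $\mu_{\{i\}}$. The matrix $\bt$ is diagonal. Its entries are $-1$ except on the first strand of each component, where they are chosen so that the entries belonging to $K_s$ have product $\lambda_s$. For links we keep only composable words, as in \cite[Section 2.1]{ENS}.

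To compare with \cite{EENS}, note that their $\mu$ is our $-\mu$ and their matrix $\boldsymbol\lambda$ is our $-\bt$. Their $a_{ij}$ is $c_iv_j$ for $i<j$, and $-c_iv_j\mu_j^{-1}$ for $i>j$. With these substitutions, \eqref{gmv} becomes their automorphism $\phi_{\sigma_j}$ term by term. Their auxiliary strand $0$ then defines the same matrices $\Phi^L,\Phi^R$. We orient meridians and longitudes to agree with these formulas, by a convention independent of $\beta$.

Let $\cB_\beta$ be obtained from $\cB_n$ by freely adjoining invertible arrows $t_i=q_it_iq_{\pi(i)}$ of degree zero and arrows $b_i,b_i^*$ of degree one, with
$$\partial b_i=\beta(v_i)-v_it_i,\qquad\partial b_i^*=\beta(c_i)-t_i^{-1}c_i.$$

\begin{prop}\label{closure}
There is an equivalence $Sh_{\Lambda_L}(\bbR^3)\simeq\D(\cB_\beta)$. Under it, $q_iN$ is the microstalk at strand $i$, the element $\mu_i$ is its meridional monodromy, and $t_i$ is transport along the framed strand.
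\end{prop}

\begin{proof}
Lemma \ref{triples} and Proposition \ref{key} apply, with the same proofs, to a disk $\Delta$ with $n$ marked points. In that case $R=\prod k[\mu_i^{\pm1}]$, and $\Gamma$ is the groupoid algebra of the punctured disk, with base points on small circles around the punctures.

Choose the standard arcs $g_i$ from a point $x_0\in\partial\Delta$ to these base points. The loops $m_i=g_i\mu_ig_i^{-1}$ freely generate the fundamental group. So $\cB$-modules are equivalent to $\cB_n$-modules, through $v_i=g_iv$ and $c_i=cg_i^{-1}$. Thus the sheaf category of the disk is $\D(\cB_n)$, and $pN$ is the stalk at $x_0$.

Represent $\beta$ by a diffeomorphism that is the identity near $\partial\Delta$ and permutes small disks around the marked points by translations. It acts strictly on the groupoids. The generator $\sigma_j$ acts by $g_j\mapsto m_jg_{j+1}$ and $g_{j+1}\mapsto g_j$. The functor $\Theta$ is natural for such automorphisms. Hence the action on the sheaf category is restriction along \eqref{gmv}.

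Attach a $2$-handle to the mapping torus of $\beta$ along $\{x_0\}\times S^1$. The result is a ball, whose interior is $\bbR^3$ with the link $L$. By descent, $Sh_{\Lambda_L}(\bbR^3)$ is therefore the dg category of the following data:
\begin{itemize}
\item an object $N\in\D(\cB_n)$;
\item an equivalence $\beta^*N\to N$;
\item a homotopy from the induced automorphism of $pN$ to the identity.
\end{itemize}

Restriction from $\D(\cB_n)$ to the derived category of the unlocalized path algebra $\cB_n^+$ is fully faithful. Indeed, derivations extend uniquely to a localization. So the standard two-term bimodule resolution of $\cB_n^+$ induces a bimodule resolution of $\cB_n$, which gives $\cB_n\otimes^{\mathbb L}_{\cB_n^+}\cB_n\simeq\cB_n$.

A morphism of derived representations of a quiver consists of a map at each vertex and a homotopy for each arrow, with no further coherence. The last two items therefore amount to equivalences $t_i:q_{\pi(i)}N\to q_iN$ and homotopies
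$$\beta(v_i)\simeq v_it_i,\qquad\beta(c_i)\simeq t_i^{-1}c_i.$$
These are exactly the cells attached in forming $\cB_\beta$. Since $\D(-)$ takes homotopy pushouts to homotopy fiber products, the category of such data is $\D(\cB_\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dga}]
As in the proof of Theorem \ref{derived}, Proposition \ref{closure} gives
$$Sh_{\Lambda_L}(\bbR^3)/Loc(\bbR^3)\simeq\D(q\cB_\beta q).$$
We compute $q\cB_\beta q$, regarded as a dg category with objects $q_i$.

There are no generating loops at $p$. So $q\cB_\beta q$ is freely generated by the $t_i^{\pm1}$ and the paths of length two through $p$, with the $\mu_i$ inverted. Let $\mathbf b$ be the row of the $b_i$ and $\mathbf b^*$ the column of the $b_i^*$. The paths of length two are the entries of
$$\bA=\mathbf c\mathbf v,\qquad\bC=\mathbf c\mathbf b,\qquad\bD=\mathbf b^*\mathbf v,\qquad\mathbf F=\mathbf b^*\mathbf b.$$
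Put $\bt=\mathrm{diag}(t_i)$. The Leibniz rule gives
\begin{gather*}
\partial\bC=\bA(\Phi^R-\bt),\qquad\partial\bD=(\Phi^L-\bt^{-1})\bA,\\
\partial\mathbf F=(\Phi^L-\bt^{-1})\bC-\bD(\Phi^R-\bt).
\end{gather*}
Replace $\bD$ and $\mathbf F$ by the new free generators
$$\bB=\bD\Phi^R+\bt^{-1}\bC,\qquad\bE=\mathbf F\bt^{-1}.$$
Then $\partial\bB=\Phi^L\bA\Phi^R-\bt^{-1}\bA\bt$. Substituting $\bD=(\bB-\bt^{-1}\bC)(\Phi^R)^{-1}$ gives
$$\partial\mathbf F=\Phi^L\bC-\bB+\bB(\Phi^R)^{-1}\bt-\bt^{-1}\bC(\Phi^R)^{-1}\bt.$$
So all three equations \eqref{eens} hold.

Since $\Phi^L\bA\Phi^R=\beta(\bA)$, the diagonal entries of $\bB$ satisfy
$$\partial\bB_{ii}=t_i^{-1}\mu_it_i-\mu_{\pi(i)}.$$
Let $\widetilde R$ be the dg subcategory generated by the $\mu_i^{\pm1}$, $t_i^{\pm1}$ and $\bB_{ii}$. It is the cellular model for chains of paths in $T$, where $T$ is cut into one square for each strand. Map $\widetilde R$ to $R$ by sending $\mu_i$ to $\mu_{\{i\}}$, sending $\bB_{ii}$ to $0$, and specializing the $t_i$ as in \eqref{eens}. This is a quasi-equivalence, since tori are aspherical.

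The category $q\cB_\beta q$ is semi-free over $\widetilde R$, and its pushout along $\widetilde R\to R$ is $\cA_L$. By left properness, $q\cB_\beta q\to\cA_L$ is a quasi-equivalence.

We now have equivalences of $Sh_{\Lambda_L}(\bbR^3)/Loc(\bbR^3)$ with both $\D(\cA_L)$ and $\D(\cC)$. Under each, the free module at $e_s$ corepresents the microstalk at $K_s$. Taking endomorphisms of these objects shows that $\cA_L$ and $\cC$ are quasi-isomorphic. The classes of $\lambda_s$ and $\mu_s$ correspond, since on both sides they are the monodromies of the microstalk.

Finally, let $K$ be a knot. Then $Y\simeq(S^3\setminus K)\vee S^2$, and $S^3\setminus K$ is aspherical. So the universal cover of $Y$ is homotopy equivalent to a wedge of $2$-spheres, permuted freely and transitively by $G$. By the Bott--Samelson theorem, $H_*(\Omega Y;k)$ is the free product $kG*k\langle x\rangle$, with $|x|=1$. Lemma \ref{ses} now gives an isomorphism of graded algebras
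\begin{equation}\label{HC}
HC_*(K)\cong\sC\big(kG*k\langle x\rangle\big).
\end{equation}
In degree $n\ge1$, this has the basis $[g_0xg_1\cdots xg_n]$ with $g_i\in G$.
\end{proof}

\subsection{Completeness}
Let $K$ be a knot with group $G$, meridian $m$ and Seifert longitude $\ell$. Let $P\subset G$ be the subgroup generated by $m$ and $\ell$.

By \eqref{HC}, $HC_1(K)=[kG\,x\,kG]$ is a nonzero free left $kG$-module. The ring $HC_0(K)$ acts on it from the left through the homomorphism
$$\rho:HC_0(K)\to kG,\qquad\lambda\mapsto\ell,\quad\mu\mapsto m,\quad[g]\mapsto g(1-m).$$
The image of $\rho$ is the subring $S=kP+kG(1-m)$.

\begin{lem}\label{linear}
Every left $S$-linear map between free left $kG$-modules is $kG$-linear.
\end{lem}

\begin{proof}
Taking matrix entries, it suffices to treat a map $f:kG\to kG$. After subtracting right multiplication by $f(1)$, we may assume $f(1)=0$. Then $f$ vanishes on $P$, and we must show $f=0$.

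Let $h=gmg^{-1}$ be a meridian, and let $z\in G$. We have $z-zh=zg(1-m)\cdot g^{-1}$, and $zg(1-m)\in S$. Therefore
$$f(z)-f(zh)=zg(1-m)f(g^{-1}).$$
Comparing with the case $z=1$ gives
$$f(zh)=f(z)+zf(h).$$
The elements $h\in G$ that satisfy this identity for all $z$ form a subgroup. Meridians generate $G$, so this subgroup is $G$. Thus $f$ restricts to a crossed homomorphism $G\to kG$ that vanishes on $P$.

Let $E$ be the exterior of $K$ in $S^3$. Choose a cell structure on $(E,\partial E)$ with a single vertex, lying on $\partial E$. This identifies such crossed homomorphisms with $H^1(E,\partial E;kG)$. By Poincar\'e--Lefschetz duality,
$$H^1(E,\partial E;kG)\cong H_2(E;kG)=H_2(\widetilde E;k).$$
The last group vanishes because the universal cover $\widetilde E$ is contractible. Hence $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
Put $H=HC_1(K)$, and let $\mathcal E$ be its endomorphism ring as a left $HC_0(K)$-module. By Lemma \ref{linear}, $\mathcal E=\End_{kG}(H)$. A ring is its own bicommutant on any nonzero free module, so
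$$\End_{\mathcal E}(H)=kG.$$
Under this identification, the action map $HC_0(K)\to\End_{\mathcal E}(H)$ is $\rho$.

An isomorphism $\phi:HC_*(K)\to HC_*(K')$ therefore induces a $k$-algebra isomorphism $\psi:kG\to kG'$ with $\psi\rho=\rho'\phi$. In particular $\psi(S)=S'$.

Knot groups are locally indicable \cite{HS}, hence left-orderable. So the units of $kG$ are the elements of $k^\times G$, and likewise for $G'$. Passing to units modulo $k^\times$, we obtain an isomorphism $\bar\psi:G\to G'$.

An element $g\in G$ lies in $S$ exactly when it lies in $P$. To see this, project to $kG/kG(1-m)=k[G/\langle m\rangle]$, where the image of $S$ is spanned by the cosets contained in $P$. Hence $\bar\psi(P)=P'$.

If $G\cong\bbZ$, both knots are trivial. Otherwise, Waldhausen's theorem \cite{Wal} shows that an isomorphism preserving the peripheral subgroup is induced by a homeomorphism of the exteriors. By the theorem of Gordon and Luecke \cite{GoL}, the knots then agree up to mirroring and orientation reversal.

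If $\phi$ preserves $\lambda$ and $\mu$, then $\bar\psi(\ell)=\ell'$ and $\bar\psi(m)=m'$. The homeomorphism then extends to an orientation-preserving homeomorphism of $S^3$ that carries $K$ to $K'$ as oriented knots. Hence the oriented knots are isotopic.
\end{proof}

\end{document}
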